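\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RH}{\mathbb H}
\newcommand{\Lam}{\mathscr L}
\newcommand{\g}{\mathfrak g}
\newcommand{\q}{\mathfrak q}
\newcommand{\bd}{\partial X}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Foliations by rank one symmetric spaces]{Codimension One Foliations by Rank One Symmetric Spaces}
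\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the $C^2$ codimension one foliations of closed manifolds whose leaves are locally isometric to a rank one symmetric space $X$ of noncompact type and of dimension at least three. Up to a finite cover, such a foliation is the suspension of an action of a cocompact lattice on the circle, or else $X$ is real hyperbolic $3$-space and the foliation is the natural one on an Inoue surface. No transverse invariant measure is assumed. The transverse variation of the leafwise geometry gives rise to a harmonic measure, and we show that this measure vanishes by studying its lift invariant under a minimal parabolic subgroup. As a consequence, when $X$ is quaternionic or octonionic hyperbolic, every leaf is compact.
\end{abstract}

\maketitle

\section*{Introduction}

This article determines the codimension one foliations whose leaves are negatively curved locally symmetric spaces of dimension at least three. Throughout, $V$ is a closed connected manifold, $X=G/K$ is a real, complex, quaternionic or octonionic hyperbolic space, and $G$ is the identity component of its isometry group. We write $\RH^n$ for real hyperbolic space. An \emph{$X$-foliation of class $C^k$} is a foliation $\Lam$ of $V$ given by charts $D_i\times T_i$, with $D_i\subset X$ a ball and $T_i$ an interval, whose coordinate changes have the form
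\[
(x,t)\longmapsto(\zeta_t x,\tau(t)),
\]
where $\zeta_t$ is an isometry of $X$, and both $\zeta$ and $\tau$ are of class $C^k$ in $t$. Every smooth codimension one foliation with a smooth leafwise metric locally isometric to $X$ is of this kind. Two $X$-foliations are \emph{isometric} if some homeomorphism carries the leaves of one isometrically onto the leaves of the other.

When $X=\RH^2$ these objects are plentiful. Every bundle over the circle whose fiber is a surface of genus at least two is an example, and in the transversely continuous category Candel's uniformization theorem \cite{Can} supplies many more. In higher dimensions there are two classical constructions. One can suspend an action on the circle of a cocompact lattice of $G$. For $X=\RH^3$ there is also a homogeneous foliation on certain Inoue surfaces. Both are recalled in Examples \ref{ex}. Our main result is that there are no others.

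\begin{main}\label{thm:main}
Suppose that $\dim X\geq3$. Let $\Lam$ be an $X$-foliation of class $C^k$, where $k\geq1$, and $k\geq 2$ if $X=\RH^3$. Then a finite cover of $\Lam$ is isometric to one of the following:
\begin{enumerate}
\item the suspension of a $C^k$ action on the circle of a torsion-free cocompact lattice $\Gamma<G$;
\item an Inoue foliation, in which case $X=\RH^3$.
\end{enumerate}
\end{main}

Nothing is assumed about invariant measures, minimality, or the topology of the leaves. In particular the lattice $\Gamma$ is part of the conclusion. It follows, for example, that a closed hyperbolic manifold of dimension at least four has no smooth codimension one foliation with a smooth hyperbolic metric along the leaves. It also follows that a $C^2$ foliation of codimension one by quaternionic or octonionic hyperbolic spaces is finitely covered by a product.

\begin{remark}
Earlier rigidity theorems for foliations with rank one leaves assume some transverse invariant structure. Pansu and Zimmer \cite{PZ} compare two leafwise locally symmetric metrics in the presence of a holonomy invariant measure. Meigniez and Nozawa \cite{MN}, extending work of Zimmer \cite{Zi}, treat Lie and Riemannian foliations. See \cite{AMV} for Mostow rigidity of solenoidal manifolds. The closest result to Theorem \ref{thm:main} is due to Arosemena Serrato \cite{Ar1,Ar2}, who classified the smooth locally free codimension one actions of simple Lie groups of \emph{higher} rank. The rigidity properties of higher rank groups are not available here, and real and complex hyperbolic lattices can have many actions on the circle.
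\end{remark}

The heart of the matter is a form of Mostow rigidity in the transverse direction.

\begin{main}\label{thm:straight}
Under the hypotheses of Theorem \ref{thm:main}, a finite cover of $\Lam$ has a topological atlas, with the same leafwise metric and the same transverse coordinates, in which the isometries $\zeta_t$ are locally independent of $t$.
\end{main}

The idea of the proof is as follows. Passing from a leaf to an infinitely near one deforms the sphere at infinity by a vector field. In codimension one a transverse covector is also a transverse density, and for this reason the conformal strain of that vector field is a finite measure. The Poisson integral of the strain is then a harmonic measure on $\Lam$ in the sense of Garnett \cite{Ga}. As in the correspondence of Connell and Mart\'inez \cite{CM}, which has its roots in the work of Furstenberg \cite{Fu}, this measure lifts to one that is invariant under a minimal parabolic subgroup $B<G$. The lift takes the place of the invariant volume in the classical arguments on invariant line fields of Mostow, Sullivan \cite{Su} and McMullen \cite{Mc}. It forces the strain to be concentrated at one point at infinity of each leaf, and that case can be ruled out.

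Section \ref{sec:prelim} collects what we need about vector fields on the sphere at infinity. Section \ref{sec:lam} describes the transverse variation of an $X$-foliation. In Section \ref{sec:straight} we construct the harmonic measure and prove Theorem \ref{thm:straight}, apart from a step special to $\RH^3$ that occupies Section \ref{sec:three}. Theorem \ref{thm:main} is deduced in Section \ref{sec:proof}, and Section \ref{sec:appl} contains applications.

\section{The action of $G$ on the sphere at infinity}\label{sec:prelim}

From now on $\dim X\geq3$. Let $o\in X$ be the point fixed by $K$. Let $A=\{a_r\}$ be the group of transvections along a unit speed geodesic $a_ro$, which tends to $\xi_\pm\in\bd$ as $r\to\pm\infty$. We normalize the metric so that the Lie algebra of $G$ is graded as
\[
\g=\g_{-2}\oplus\g_{-1}\oplus\g_0\oplus\g_1\oplus\g_2,\qquad \Ad(a_r)=e^{jr}\ \text{ on }\g_j.
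\]
Here $\g_{\pm2}=0$ exactly when $X$ is real hyperbolic. We have $\g_0=\mathfrak m\oplus\mathfrak a$, where $\mathfrak m$ is the Lie algebra of the centralizer $M$ of $A$ in $K$. Put
\[
N=\exp(\g_{-1}\oplus\g_{-2}),\qquad N^+=\exp(\g_1\oplus\g_2),\qquad B=MAN^+.
\]
Then $B$ is the stabilizer of $\xi_+$, and $N^+$ is transitive on $\bd\setminus\{\xi_+\}$. The map $n\mapsto n\xi_+$ identifies $N$ with $\bd\setminus\{\xi_-\}$. For $n\in N$ we have $a_rna_{-r}\to1$ as $r\to+\infty$.

Fix a $K$-invariant Euclidean norm on $\g$ for which the $\g_j$ are orthogonal. For $x=go$ set $|Z|_x=|\Ad(g^{-1})Z|$. Each $Z\in\g$ is a vector field on $\bd$. Its value at $n\xi_+$, in the left invariant frame of $N$, is the component of $\Ad(n^{-1})Z$ in $\g_{-1}\oplus\g_{-2}$. Hence, if $\gamma$ is a geodesic ray ending at $\xi$,
\begin{equation}\label{eq:eval}
|Z(\xi)|\leq Ce^{-r}|Z|_{\gamma(r)}\qquad(r\geq0).
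\end{equation}
The left side is measured in a fixed Riemannian metric on $\bd$, and $C$ is uniform for $\gamma(0)$ in a compact set.

Write a vector field on $N$ in the left invariant frame as $Y=Y_{-1}+Y_{-2}$, with $Y_j\colon N\to\g_j$. We regard $U\in\g_{-1}$ also as a left invariant derivation. The field $Y$ is \emph{contact} if
\begin{equation}\label{eq:contact}
UY_{-2}+[U,Y_{-1}]=0\qquad\text{for all }U\in\g_{-1}.
\end{equation}
In the real hyperbolic case this condition is empty. The \emph{strain} $SY$ of a contact field is the class of the endomorphism $U\mapsto UY_{-1}$ in
\[
\q=\End(\g_{-1})/\ad\g_0.
\]
These notions are intrinsic. The sphere $\bd$ carries a $G$-invariant distribution modeled on $\g_{-1}$, with a $G$-invariant reduction of its structure group to $MA$. A field is contact when its flow preserves the distribution, and $SY$ is, up to sign, the Lie derivative of the reduction (compare \cite{KR}). Thus $SY$ is a section of the bundle $\mathcal Q=G\times_B\q$, the operator $S$ commutes with $G$, and $S$ vanishes on $\g$. The group $AN^+$ acts trivially on $\q$, so $\mathcal Q$ has a $G$-invariant metric. All of this applies equally to vector fields with distributional coefficients. For $X=\RH^3$, the operator $S$ is $\bar\partial$ on the Riemann sphere.

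\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item No nonzero vector of $\q$ is annihilated by $[\g_{-1},\g_1]$.
\item If $X\neq\RH^3$, every distributional contact field on $N$ with zero strain belongs to $\g$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $\g_0$ that is orthogonal to $[\g_{-1},\g_1]$ for the Killing form acts trivially on $\g_{-1}$, and is therefore zero. So $[\g_{-1},\g_1]=\g_0$. A vector of $\q$ annihilated by $\mathfrak m$ lifts to an endomorphism commuting with $\mathfrak m$. The $\mathfrak m$-module $\g_{-1}$ is the standard module of one of
\[
\mathfrak{so}(m)\ (m\geq2),\qquad \mathfrak u(m),\qquad \mathfrak{sp}(m)\oplus\mathfrak{sp}(1),
\]
or it is the spin module of $\mathfrak{spin}(7)$. The commutant is $\C$ for $\mathfrak{so}(2)$ and $\mathfrak u(m)$, and $\R$ otherwise. In every case it lies in $\ad\g_0$. This proves (1).

For smooth fields, (2) is the infinitesimal Liouville theorem: $\g$ is the Tanaka prolongation of $(\g_{-2}\oplus\g_{-1},\g_0)$, see \cite[\S\S2 and 5]{Ya}. The equations are left invariant, so left convolution approximates a distributional solution by smooth ones. As $\g$ is finite dimensional, the limit lies in $\g$.
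\end{proof}

A distributional section $\beta$ of $\mathcal Q$ is a \emph{measure section} if it is given by a vector valued Radon measure in each chart. It then has a polar decomposition $\beta=f|\beta|$, where $|\beta|$ is a nonnegative generalized function and $f$ is a unit section defined $|\beta|$-almost everywhere. If $\sigma_x$ denotes the visual probability measure at $x\in X$, then $|\beta|\sigma_x$ is a finite measure on $\bd$. Its total mass is a harmonic function of $x$, the \emph{Poisson integral} of $|\beta|$.

\section{Foliations by symmetric spaces}\label{sec:lam}

\begin{examples}\label{ex}
\begin{enumerate}
\item Let a torsion-free cocompact lattice $\Gamma<G$ act on $S^1$ by $C^k$ diffeomorphisms. The \emph{suspension} of this action is $\Gamma\bs(X\times S^1)$, foliated by the images of the slices $X\times\{t\}$.
\item Let $Q\in\mathrm{SL}(3,\Z)$ have a real eigenvalue $\omega>1$ and nonreal eigenvalues $\alpha,\bar\alpha$. In eigencoordinates, $\Z^3$ is a lattice of $\C\times\R$ preserved by $(z,t)\mapsto(\alpha z,\omega t)$. Write $\RH^3=\C\times(0,\infty)$. The translations in this lattice and the map
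\[
(z,y,t)\longmapsto(\alpha z,|\alpha|y,\omega t)
\]
generate a group acting freely, properly and cocompactly on $\RH^3\times\R$. With the holomorphic coordinates $(t+iy^{-2},z)$, the quotient is an Inoue surface \cite{In}. We call its foliation by the images of the slices $\RH^3\times\{t\}$ an \emph{Inoue foliation}.
\end{enumerate}
\end{examples}

Let $\Lam$ be an $X$-foliation of class $C^1$. Passing to a finite cover, we assume that $\zeta_t\in G$ and $\tau'>0$ for all coordinate changes. We use a finite atlas whose balls $D_i$ are centered at $o$, and we put $T=\coprod T_i$.

Since the leaves are complete, the inverses of the charts extend to a map $\Phi\colon X\times T\to V$ which restricts on each $X\times\{t\}$ to a locally isometric covering of a leaf. A \emph{transition} is a pair $(\tau,\zeta)$, consisting of an increasing $C^1$ diffeomorphism between open intervals of $T$ and a $C^1$ map from its domain to $G$, such that
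\[
\Phi(\zeta_tx,\tau(t))=\Phi(x,t)\qquad\text{for all }x\in X.
\]
Coordinate changes are transitions, because a local isometry is determined by its germ. Composing them along a path, we see that every point of $X\times T$ is sent into some $D_i\times T_i$ by a transition. Consequently $\Phi$ is a local homeomorphism, and two points with the same image are related by a unique germ of transition. Countably many transitions contain all the germs, so a Lebesgue null subset of $T$ can always be enlarged to an invariant one.

The quotient of $G\times T$ by the relations $(g,t)\sim(\zeta_tg,\tau(t))$ is a principal $K$-bundle $\hat V$ over $V$, on which $G$ acts locally freely on the right. This is the $K$-bundle lamination of \cite{CM}.

\subsection{The transverse variation}

Choose a function $\psi\geq0$ on $X\times T$, compactly supported in $\coprod D_i\times T_i$, whose sum over each fiber of $\Phi$ is $1$. We require $\psi$ and all its derivatives in $x$ to be continuous. Summing over the germs of transitions at $t$, define
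\[
w_t(x)=\sum\psi(\zeta_tx,\tau(t))\,\tau'(t),\qquad
\phi_t(x)=-\sum\psi(\zeta_tx,\tau(t))\,\zeta_t^{-1}\zeta_t'.
\]
The sums are locally finite. The positive function $w_t$ measures the distance to an infinitely near leaf, and $\phi_t\colon X\to\g$ is an infinitesimal identification with that leaf. By the chain rule, every transition satisfies
\begin{equation}\label{eq:trans}
\begin{split}
\tau'(t)\,w_{\tau(t)}(\zeta_tx)&=w_t(x),\\
\tau'(t)\,\phi_{\tau(t)}(\zeta_tx)&=\Ad(\zeta_t)\phi_t(x)+\zeta_t'\zeta_t^{-1}.
\end{split}
\end{equation}
Let $d$ denote the differential in $x$. By \eqref{eq:trans}, the quantities $|d\phi_t|_x/w_t(x)$ and $|d\log w_t|$ descend to continuous functions on the compact space $V$. Therefore
\begin{equation}\label{eq:bounds}
|d\phi_t|_x\leq Cw_t(x),\qquad |d\log w_t|\leq C.
\end{equation}

The function $w_t$ may grow exponentially at a large rate along some rays. The next lemma says that on average it does not grow at all. It is the basic use of the codimension one hypothesis. Let $W_t(r)$ be the mean of $w_t$ over the sphere of radius $r$ about $o$.

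\begin{lemma}\label{lem:mean}
The integrals $\int_TW_t(r)\,dt$ are bounded independently of $r\geq0$.
\end{lemma}

\begin{proof}
By \eqref{eq:trans}, the measure $w_t(go)\,dg\,dt$ on $G\times T$ descends to a finite measure $\lambda$ on $\hat V$. Let $\hat D_i=\{g:go\in D_i\}$. The set $\hat D_i\times T_i$ embeds in $\hat V$, and hence so does its right translate $\hat D_ia_r\times T_i$. As $G$ is unimodular,
\[
\int_{T_i}\int_{\hat D_i}w_t(ga_ro)\,dg\,dt\leq\lambda(\hat V).
\]
The set $\hat D_i$ is left $K$-invariant, and $K$ is transitive on spheres. So the inner integral equals $\int_{\hat D_i}W_t(\operatorname{dist}(o,ga_ro))\,dg$. This distance differs from $r$ by at most the radius of $D_i$. By \eqref{eq:bounds}, the inner integral is therefore at least a positive constant times $W_t(r)$.
\end{proof}

\section{Proof of Theorem \ref{thm:straight}}\label{sec:straight}

\subsection{The vector field at infinity}

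\begin{proposition}\label{prop:Y}
For almost every $t\in T$ and almost every $\xi\in\bd$, the limit
\[
Y_t(\xi)=\lim_{r\to\infty}\phi_t(\gamma(r))(\xi)
\]
exists and does not depend on the ray $\gamma$ ending at $\xi$. The function $t\mapsto\|Y_t\|_{L^1}$ is locally integrable. For almost every $t$, the field $Y_t$ is contact and $\beta_t=SY_t$ is a measure section. The Poisson integrals $h_t$ of the $|\beta_t|$ satisfy $\int_Th_t(o)\,dt<\infty$. Finally, for every transition and almost every $t$,
\begin{equation}\label{eq:Ytrans}
\tau'(t)Y_{\tau(t)}=(\zeta_t)_*Y_t+\zeta_t'\zeta_t^{-1},\qquad
\tau'(t)\beta_{\tau(t)}=(\zeta_t)_*\beta_t.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:eval} and \eqref{eq:bounds}, the derivative in $r$ of $\phi_t(\gamma(r))(\xi)$ is at most $Ce^{-r}w_t(\gamma(r))$. For rays issuing from $o$, Lemma \ref{lem:mean} shows that this bound is integrable in $(t,\xi,r)$. This gives the convergence, both almost everywhere and in $L^1(\bd)$ for almost every $t$, and it gives the local integrability of $\|Y_t\|_{L^1}$.

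Where $e^{-r}w_t(\gamma(r))$ is integrable in $r$ it tends to zero, by \eqref{eq:bounds}. Two rays ending at $\xi$ stay a bounded distance apart, so they give the same limit. The first formula in \eqref{eq:Ytrans} now follows from \eqref{eq:trans}. The second will follow from the first.

We compute the strain in the chart $N$. Put
\[
E(n,r)=\Ad(n^{-1})\phi_t(na_ro),
\]
and let $E_j$ be its component in $\g_j$. As $r\to\infty$, the functions $E_{-1}$ and $E_{-2}$ converge in $L^1_{\rm loc}(N)$ to the components of $Y_t$. For a unit vector $U\in\g_{-1}$, the curve $s\mapsto n\exp(sU)a_ro$ has speed $O(e^r)$. Differentiating $E$ along it, we find that $UE+[U,E]$ is $\Ad(n^{-1})$ applied to a vector of norm $O(e^rw_t)$ at the point $na_ro$. The component of this expression in $\g_j$ is therefore $O(e^{(j+1)r}w_t)$. In particular
\begin{equation}\label{eq:E}
\begin{split}
UE_{-2}+[U,E_{-1}]&=O\big(e^{-r}w_t(na_ro)\big),\\
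UE_{-1}+[U,E_0]&=O\big(w_t(na_ro)\big).
\end{split}
\end{equation}

Let $n$ range over a bounded set. The ray $r\mapsto na_ro$ stays uniformly close to the ray from $o$ to $n\xi_+$. So the integral of $w_t(na_ro)$ over that set is $O(W_t(r))$. By Lemma \ref{lem:mean} and Fatou's lemma, the function $W_t^*=\liminf_{r\to\infty,\,r\in\Z}W_t(r)$ is integrable on $T$.

Let $r\to\infty$ along a sequence realizing this lower limit. The first line of \eqref{eq:E} gives the contact equation \eqref{eq:contact}. In the second line, the endomorphism $U\mapsto[U,E_0]$ belongs to $\ad\g_0$. Hence $SY_t$ is a limit, in the sense of distributions, of functions whose $L^1$ norm on the bounded set is $O(W_t^*)$. The sphere is covered by bounded open subsets of two such charts. So $\beta_t$ is a measure section and $h_t(o)\leq CW_t^*$.
\end{proof}

\subsection{The harmonic measure and its lift}

By \eqref{eq:Ytrans}, the measure $h_t(x)\,d{\rm vol}(x)\,dt$ is invariant under transitions. It is locally finite by Harnack's inequality, so it descends to a finite measure $\mu$ on $V$. Since the $h_t$ are harmonic, $\mu$ is a harmonic measure on $\Lam$. Our goal is to prove that $\mu=0$.

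Pull back the generalized function $|\beta_t|$ by the submersion $g\mapsto g\xi_+$, and consider the measure
\begin{equation}\label{eq:lift}
|\beta_t|(g\xi_+)\,dg\,dt
\end{equation}
on $G\times T$. It too is invariant under transitions, and it descends to a measure $\hat\mu$ on $\hat V$ which projects to $\mu$. Right multiplication by an element of $B$ preserves both $dg$ and the point $g\xi_+$. Hence $\hat\mu$ is a finite $B$-invariant measure. It is the lift of $\mu$ considered in \cite{CM}, although we only need the explicit formula \eqref{eq:lift}.

\begin{proposition}\label{prop:atom}
For almost every $t$, the support of $\beta_t$ contains at most one point.
\end{proposition}

\begin{proof}
Write $\beta_t=f_t|\beta_t|$, and view the unit section $f_t$ as a function $G\to\q$ satisfying $f_t(gb)=b^{-1}f_t(g)$ for $b\in B$. By \eqref{eq:Ytrans}, the map $(g,t)\mapsto f_t(g)$ descends to a bounded measurable function $f$ on $\hat V$, defined $\hat\mu$-almost everywhere. It is $A$-invariant.

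We first apply Hopf's argument. If $z\in\hat V$ and $n\in N$, the points $za_{-r}$ and $zna_{-r}$ are asymptotic as $r\to\infty$. So backward Birkhoff averages of continuous functions agree at $z$ and $zn$. Since $f$ is $A$-invariant, it is an almost everywhere limit of such averages. Thus there is a $\hat\mu$-conull set on which $f(z)=f(zn)$ whenever both points belong to it.

For a continuous function $p$ on $\bd$ and a test function $\chi$ on $G\times N$, unimodularity gives
\[
\int_G\int_N\chi(u,n)\,p(un\xi_+)\,dn\,du=\int_G\Big(\int_N\chi(gn^{-1},n)\,dn\Big)p(g\xi_+)\,dg.
\]
By approximation this holds for $p=|\beta_t|$, and then for all Borel functions $\chi\geq0$. We apply it to the complement of the conull set above. It shows that for almost every $t$ and Haar almost every $u\in G$, the function $n\mapsto f_t(un)$ is constant almost everywhere with respect to $|\beta_t|(un\xi_+)\,dn$.

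Fix such a $t$, and suppose that the support of $\beta_t$ has more than one point. For $\xi\neq u\xi_-$, let $u[\xi]$ be the element of $uN$ that sends $\xi_+$ to $\xi$. By Fubini's theorem there are distinct points $\xi,\xi'$, over which $f_t$ is defined, such that
\begin{equation}\label{eq:parallel}
f_t(u[\xi])=f_t(u[\xi'])
\end{equation}
for almost every $u$. Both sides are continuous in $u$. So \eqref{eq:parallel} holds whenever $u\xi_-\notin\{\xi,\xi'\}$.

Choose $g$ with $g\xi_+=\xi$, and put $v=f_t(g)$. This unit vector does not change when $g$ is multiplied on the right by an element of $N^+$. Let $U\in\g_1$ and $0\neq U'\in\g_{-1}$, and put $n=\exp U'$. Since $N^+$ is transitive on $\bd\setminus\{\xi_+\}$, we may arrange that $gn\xi_+=\xi'$. For small $s$ write
\[
\exp(-sU)\,n=n_sb_s,\qquad n_s\in N,\quad b_s\in B.
\]
For $u=g\exp(sU)$ we have $u[\xi]=u$ and $u[\xi']=un_s=gnb_s^{-1}$. Then \eqref{eq:parallel} reads $v=b_sf_t(gn)$. Taking $s=0$ gives $f_t(gn)=v$, and so $b_sv=v$ for all small $s$.

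The derivative of $b_s$ at $s=0$ is the component of $-\Ad(n^{-1})U$ in $\g_0\oplus\g_1\oplus\g_2$. Its part in $\g_0$ is $[U',U]$, and $\g_1\oplus\g_2$ acts trivially on $\q$. Hence $[\g_{-1},\g_1]$ annihilates $v$, contrary to Lemma \ref{lem:alg}(1).
\end{proof}

\subsection{Straightening the atlas}

\begin{proposition}\label{prop:Killing}
Under the hypotheses of Theorem \ref{thm:main}, $Y_t\in\g$ for almost every $t$.
\end{proposition}

\begin{proof}[Proof for $X\neq\RH^3$]
By Proposition \ref{prop:atom}, the strain of $Y_t$ vanishes on the complement of one point. By Lemma \ref{lem:alg}(2), $Y_t$ agrees there with an element of $\g$. Since $Y_t$ is an integrable function, it equals that element.
\end{proof}

For $X=\RH^3$ the field $Y_t$ could have a pole. We exclude this in Section \ref{sec:three}.

\begin{proof}[Proof of Theorem \ref{thm:straight}]
The function $t\mapsto Y_t\in\g$ is locally integrable. So on each $T_i$ the equation $c_t'=Y_tc_t$ has a locally absolutely continuous solution with values in $G$. Replace $\Phi$ by the local homeomorphism $(x,t)\mapsto\Phi(c_tx,t)$. This changes neither the leafwise metric nor the transverse coordinates. A transition $(\tau,\zeta)$ is replaced by the one with isometries $c_{\tau(t)}^{-1}\zeta_tc_t$. This function of $t$ is locally absolutely continuous. Viewing $G$ as a matrix group, its derivative is
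\[
c_{\tau(t)}^{-1}\big(-\tau'(t)Y_{\tau(t)}\zeta_t+\zeta_t'+\zeta_tY_t\big)c_t,
\]
which vanishes almost everywhere by \eqref{eq:Ytrans}. The new isometries are therefore constant.
\end{proof}

\section{Leaves of dimension three}\label{sec:three}

We now prove Proposition \ref{prop:Killing} when $X=\RH^3$ and $\Lam$ is of class $C^2$. The argument is in the spirit of the study of conformal holonomies of Anosov systems, as in \cite{Gh2}. Here $\bd$ is the Riemann sphere, $\g$ is its algebra of holomorphic vector fields, and $\g_{\pm2}=0$. If $\beta_t=0$ then $Y_t\in\g$. So we assume that the invariant set $T_0=\{t:\beta_t\neq0\}$ has positive measure, and we seek a contradiction.

For almost every $t\in T_0$, Proposition \ref{prop:atom} says that $\bar\partial Y_t$ is a point mass. Hence $Y_t$ is meromorphic with a single simple pole $p_t$. The quadratic differential $q_t=Y_t'''(z)\,dz^2$ does not depend on the choice of projective coordinate $z$. In a coordinate with $p_t=\infty$, the field $Y_t$ is a cubic polynomial, and $q_t$ is a nonzero constant multiple of $dz^2$. By \eqref{eq:Ytrans},
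\begin{equation}\label{eq:q}
\tau'(t)\,q_{\tau(t)}=(\zeta_t)_*q_t.
\end{equation}
Modulo positive scalars, the quadratic differentials of this type form a circle bundle over the sphere. Let $\Theta(t)$ be the class of $q_t$ in this compact manifold.

The measure $\hat\mu$ is carried by the pairs $(g,t)$ with $t\in T_0$ and $g\xi_+=p_t$. For such a pair, $r\mapsto ga_{-r}o$ is a ray ending at $\eta=g\xi_-$. The map $(g,t)\mapsto(t,\eta)$ sends the class of \eqref{eq:lift} to the Lebesgue class on $T_0\times\bd$.

\subsection{Typical rays}

\begin{lemma}\label{lem:ray}
For almost every $(t,\eta)\in T_0\times\bd$, we have $w_t(\gamma(r))=O(e^{-3r/2})$ along each ray $\gamma$ ending at $\eta$. Along these rays $\phi_t$ converges to an element $\phi^\eta\in\g$. The vector fields $\phi^\eta$ and $Y_t$ have the same value and the same derivative at $\eta$.
\end{lemma}

\begin{proof}
The function $h_t$ is a multiple of the Poisson kernel at $p_t$. So $h_t(ga_{-r}o)=e^{-2r}h_t(go)$ when $g\xi_+=p_t$. The function $R=\log(h_t/w_t)$ descends to $\hat V$, and $R(za_{-1})-R(z)$ is bounded. By Birkhoff's theorem $R(za_{-r})/r$ converges $\hat\mu$-almost everywhere, and by recurrence the limit is zero. Thus $w_t(ga_{-r}o)=e^{-2r+o(r)}$, which gives the first assertion.

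Since $\g_{\pm2}=0$, we have $|Z|_x\leq e^{\operatorname{dist}(x,y)}|Z|_y$. With \eqref{eq:bounds}, this shows that $\phi_t(\gamma(r))$ converges to some $\phi^\eta$, independent of the ray, and that
\begin{equation}\label{eq:tail}
|\phi^\eta-\phi_t(\gamma(r))|_{\gamma(r)}=O(e^{-3r/2}).
\end{equation}
By the definition of $Y_t$, we have $\phi^\eta(\eta)=Y_t(\eta)$ for almost every $\eta$.

Fix $t$. Up to a null set, the sphere is a countable union of sets on each of which this equality holds and the above estimates are uniform for rays from $o$. Let $\eta,\eta'$ be points of one such set at distance $e^{-r}$. At time $r$ the corresponding rays are a bounded distance apart. By \eqref{eq:bounds} and \eqref{eq:tail}, the norm there of $\phi^\eta-\phi^{\eta'}$ is $O(e^{-3r/2})$. Then \eqref{eq:eval} gives
\[
|Y_t(\eta')-\phi^\eta(\eta')|=O(e^{-5r/2}).
\]
If $\eta\neq p_t$ is not isolated in that set, the holomorphic field $Y_t-\phi^\eta$ must have zero derivative at $\eta$.
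\end{proof}

\subsection{Comparison of neighboring leaves}

\begin{lemma}\label{lem:hol}
For almost every $(t,\eta)\in T_0\times\bd$ there are an open interval $I\ni t$ and a $C^1$ curve $F\colon I\to G$, with $F(t)=1$ and $F'(t)=\phi^\eta$, having the following property. Almost every $s\in I$ lies in $T_0$ and, unless $F(s)\eta=p_s$, the ratio $F(s)^*q_s/q_t$ is real and positive at $\eta$.
\end{lemma}

\begin{proof}
Fix a compact set $\Omega\subset G\times T$ whose interior maps onto $\hat V$. By compactness there are $\delta>0$ and finitely many transitions, which we call \emph{elementary}, with the following property. For each $(g,t)\in\Omega$, one of them is defined on $(t-\delta,t+\delta)$ and sends $(ga_{-1},t)$ into $\Omega$. We may take their $C^2$ norms, and those of the inverses of their transverse parts, to be bounded.

Let $(g,t)$ be typical for \eqref{eq:lift}, and put $\eta=g\xi_-$. Start with a transition sending $(g,t)$ into $\Omega$, and compose successively with elementary ones. We obtain transitions $(\tau_j,\zeta_j)$ such that
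\[
(\zeta_{j,t}\,ga_{-j},\tau_j(t))\in\Omega\qquad(j\geq0).
\]
By \eqref{eq:trans} and Lemma \ref{lem:ray}, $\tau_j'(t)=O(e^{-3j/2})$. These derivatives are summable. The usual $C^2$ distortion estimate therefore provides an interval $I\ni t$ on which all the $(\tau_j,\zeta_j)$ are defined and
\begin{equation}\label{eq:dist}
\tfrac12\tau_j'(t)\leq\tau_j'(s)\leq2\tau_j'(t).
\end{equation}

Put $F_j(s)=\zeta_{j,s}^{-1}\zeta_{j,t}$. If $\bar\zeta$ denotes the isometry part of the elementary transition used at the next step, then
\[
F_j(s)^{-1}F_{j+1}(s)=\zeta_{j,t}^{-1}\Big(\bar\zeta_{\tau_j(s)}^{-1}\,\bar\zeta_{\tau_j(t)}\Big)\zeta_{j,t}.
\]
The middle factor equals $1$ at $s=t$, and its logarithmic derivative in $s$ is $O(e^{-3j/2})$. Also $\|\Ad(\zeta_{j,t}^{-1})\|=O(e^j)$. Hence the $F_j$ converge in $C^1(I)$ to a curve $F$. By \eqref{eq:trans},
\[
F_j'(t)=-\zeta_{j,t}^{-1}\zeta_{j,t}'=\phi_t(ga_{-j}o)+O(e^{-j/2}),
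\]
and so $F'(t)=\phi^\eta$.

By the theorems of Lebesgue and Egorov, $T_0$ is, up to a null set, an increasing union of sets on which $\Theta$ is uniformly approximately continuous. This means that for each $\eps>0$, the proportion of $s\in(t'-\delta',t'+\delta')$ with $s\notin T_0$ or $\operatorname{dist}(\Theta(s),\Theta(t'))>\eps$ tends to zero with $\delta'$, uniformly for $t'$ in the set. Each point of $\hat V$ has finitely many representatives in $\Omega$. Poincar\'e recurrence for $a_{-1}$ therefore shows that, for typical $(g,t)$, the points $\tau_j(t)$ visit one of these sets infinitely often.

The intervals $\tau_j(I)$ shrink to zero length, and the distortion is bounded by \eqref{eq:dist}. So along a subsequence of these times, for almost every $s\in I$, we eventually have $\tau_j(s)\in T_0$, and
\begin{equation}\label{eq:Theta}
\operatorname{dist}\big(\Theta(\tau_j(s)),\Theta(\tau_j(t))\big)\longrightarrow0.
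\end{equation}
In particular $s\in T_0$.

By \eqref{eq:q}, the value of $F_j(s)^*q_s/q_t$ at $\eta$ is a positive multiple of the value of $q_{\tau_j(s)}/q_{\tau_j(t)}$ at $\zeta_{j,t}\eta$. This last point and the pole of $q_{\tau_j(t)}$ are the images of $\xi_-$ and $\xi_+$ under $\zeta_{j,t}ga_{-j}$, which stays in a compact subset of $G$. They are therefore uniformly separated. By \eqref{eq:Theta}, the argument of the ratio tends to zero along the subsequence. Since $F_j(s)\to F(s)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Killing} for $X=\RH^3$]
Choose a density point $t$ of $T_0$ at which $\Theta$ is approximately continuous, and for which Lemmas \ref{lem:ray} and \ref{lem:hol} hold for almost every $\eta$. Take a coordinate $z$ in which $q_t=dz^2$. Then $Y_t'$ is a polynomial of degree two, so the four functions
\[
1,\qquad\re\eta,\qquad\im\eta,\qquad\im Y_t'(\eta)
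\]
are linearly independent over $\R$. We can choose four points $\eta_1,\dots,\eta_4\in\C$, satisfying the two lemmas, on which these functions remain independent.

There is a sequence $s\to t$, with $s\neq t$, along which $\Theta(s)\to\Theta(t)$ and the conclusion of Lemma \ref{lem:hol} holds at all four points. Up to a positive factor,
\[
q_s=\frac{e^{i\theta_s}\,dz^2}{(1-\kappa_sz)^4},\qquad\theta_s\to0,\quad\kappa_s\to0.
\]
Let $\eta$ be one of the $\eta_i$ and $F$ its curve. The M\"obius map $F(s)$ has value $\eta+O(|s-t|)$ at $\eta$, and its complex derivative there is $1+(s-t)Y_t'(\eta)+o(|s-t|)$. Setting the argument of $F(s)^*q_s/q_t$ equal to zero gives
\[
2(s-t)\im Y_t'(\eta)+\theta_s+4\im(\kappa_s\eta)=o\big(|s-t|+|\kappa_s|\big).
\]
By the choice of the four points, this implies
\[
|s-t|+|\theta_s|+|\kappa_s|=o\big(|s-t|+|\kappa_s|\big),
\]
which is absurd. Hence $T_0$ has measure zero.
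\end{proof}

This completes the proof of Theorem \ref{thm:straight}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In the atlas of Theorem \ref{thm:straight}, the vertical lines form a Riemannian flow transverse to $\Lam$. For smooth foliations this situation is governed by the theorems of Ghys \cite{Gh1} and Carri\`ere \cite{Car}. Because of our low regularity we give a direct argument.

Let $\Lambda=\pi_1(V)$. The projections $(x,t)\mapsto x$ continue to a developing map $D\colon\tilde V\to X$, equivariant for a homomorphism $\rho\colon\Lambda\to G$. On each leaf of the lifted foliation, $D$ is a local isometry from a complete manifold to $X$, and hence an isometry. So the one-manifold $D^{-1}(o)$ meets each leaf exactly once. This gives a bijection $\tilde V\to X\times D^{-1}(o)$. Following leafwise paths through finitely many charts shows that it is a homeomorphism. In particular $D^{-1}(o)$ is a line, and it inherits a $C^k$ structure from $T$. Thus
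\[
V=\Lambda\bs(X\times\R),\qquad\hat V=\Lambda\bs(G\times\R),
\]
where $\Lambda$ acts on the first factor through $\rho$, and on $\R$ by increasing $C^k$ diffeomorphisms. The diagonal actions are free, proper and cocompact. The closure $H$ of $\rho(\Lambda)$ is therefore a cocompact subgroup of $G$.

If $H$ is discrete, we pass to a finite cover for which $\Gamma=\rho(\Lambda)$ is torsion-free. Then $D$ descends to a fiber bundle $V\to\Gamma\bs X$. Its fiber $\R/\ker\rho$ is compact, hence a circle, and $\Lam$ is the suspension of the action of $\Gamma$ on this circle. This is case (1) of the theorem. For the rest of the section we assume that $H$ is not discrete.

\subsection{The closure of the holonomy group}

\begin{lemma}\label{lem:abelian}
The identity component $H^0$ is abelian.
\end{lemma}

\begin{proof}
Since $\hat V$ is compact, there is a neighborhood $\mathcal U$ of $1$ in $G$ whose nontrivial elements fix no point of $\hat V$. If $\rho(\lambda)\in\mathcal U$ and $\lambda t=t$, then $\rho(\lambda)$ fixes the class of $(1,t)$, and so $\lambda=1$. Thus every nontrivial element of $\rho^{-1}(\mathcal U)$ acts on $\R$ without fixed points. We write $\lambda<\lambda'$ if $\lambda t<\lambda't$ for all $t$.

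Let $\mathcal B_\eps$ be the exponential of the open $\eps$-ball of $\g$, and put $\Lambda_\eps=\rho^{-1}(\mathcal B_\eps)$. There is an integer $J$ such that, for all small $\eps$, among any $J$ elements of $\mathcal B_{2\eps}$ there are two whose quotient lies in $\mathcal B_\eps$. Fix such an $\eps$, with $\mathcal B_{2\eps}^2\subset\mathcal U$. Choose $\delta$ so that $\|\Ad(g)^j\|\leq2$ for $g\in\mathcal B_\delta$ and $|j|\leq J$.

As $H$ is not discrete, $\Lambda_\eps$ contains an element $a>1$. By properness we can choose it so that $a\cdot0$ is minimal. We claim that $a$ commutes with every $b\in\Lambda_\delta$. Otherwise, after replacing $b$ by its inverse if necessary, we have $bab^{-1}<a$. The elements $a^{(j)}=b^jab^{-j}$, for $0\leq j\leq J$, then lie in $\Lambda_{2\eps}$ and satisfy
\[
a=a^{(0)}>a^{(1)}>\dots>a^{(J)}>1.
\]
For some $i<j$, the quotient $(a^{(j)})^{-1}a^{(i)}$ lies in $\Lambda_\eps$. It is strictly between $1$ and $a$, which contradicts the choice of $a$.

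Choose a topological coordinate on $\R$ in which $a$ is the unit translation. An element of $\Lambda_\delta$ commutes with $a$, so its displacement function has oscillation less than $1$. A commutator of two such elements therefore moves $0$ by at most $2$. Its image under $\rho$ is also bounded. By properness there are only finitely many such commutators. So the commutator map takes finitely many values on pairs of elements of $H\cap\mathcal B_\delta$, and $H^0$ is abelian.
\end{proof}

\begin{lemma}\label{lem:N}
The space $X$ is real hyperbolic and, after a conjugation, $H^0=N$ and $H\subset MAN$.
\end{lemma}

\begin{proof}
Being cocompact, $H$ preserves no proper totally geodesic subspace of $X$. So $H^0$ is not compact, since otherwise its fixed set would be such a subspace. Hence the abelian group $H^0$ contains a nonelliptic element, and it fixes exactly one or two points of $\bd$. There cannot be two, because $H$ preserves no geodesic. So $H$ fixes a point at infinity, and we may assume that $H\subset MAN$.

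By cocompactness, $H$ contains an element outside $MN$. After conjugating and possibly inverting it, we may write it as $u=m_0a_r$ with $m_0\in M$ and $r>0$. Given $n\in N$, write $u^{-j}nu^j=x_jy_j$, with $x_j\in H$ and $y_j$ in a fixed compact subset of $MAN$. Then
\[
n=(u^jx_ju^{-j})(u^jy_ju^{-j}),
\]
and the second factor accumulates at a point of $MA$. Since $H$ is closed, $nb\in H$ for some $b\in MA$. Along a sequence with $m_0^j\to1$, the conjugates $u^j(nb)u^{-j}$ converge to $b$. So $b\in H$, and hence $n\in H$.

Thus $N\subset H^0$. It follows that $N$ is abelian, which means that $X$ is real hyperbolic. Since $MA$ acts faithfully on $N$, we get $H^0=N$.
\end{proof}

\subsection{The Inoue case}

Write $N=\R^m$, so that $m=\dim X-1\geq2$. The homomorphism $\rho$ is injective. Indeed, a nontrivial kernel would act cocompactly on $\R$, and properness would then make $\rho(\Lambda)$ discrete.

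Choose $\lambda_1\in\Lambda$ with $u=\rho(\lambda_1)\notin MN$. We may assume that $u\in MA$, and that $u$ acts on $N$ as a similarity of ratio $\varrho<1$. The subgroup $\langle u\rangle N$ is open and cocompact in $H$. After passing to a finite cover, it is equal to $H$.

The group $\Lambda_0=\rho^{-1}(N)$ is abelian and has dense image in $N$. It acts freely, properly and cocompactly on the product of a horosphere with $\R$, which is homeomorphic to $\R^{m+1}$. So $\Lambda_0\cong\Z^{m+1}$, and $\lambda_1$ acts on it by a matrix $Q\in\mathrm{GL}(m+1,\Z)$. The linear map $\Lambda_0\otimes\R\to N$ is surjective and equivariant. Therefore $Q$ has $m$ eigenvalues of modulus $\varrho$, and one real eigenvalue $\omega$ of modulus $\varrho^{-m}>1$.

The characteristic polynomial of $Q$ is irreducible, since a nonconstant monic integral factor not vanishing at $\omega$ would have a nonzero constant term of modulus less than $1$. We now use an observation of Smyth \cite{Sm}. Suppose that $\alpha$ and $\alpha'$ are roots of modulus $\varrho$, with $\alpha'\notin\{\alpha,\bar\alpha\}$. Apply to the relation $\alpha\bar\alpha=\alpha'\bar\alpha'$ a Galois automorphism sending $\alpha$ to $\omega$. The right side still has modulus $\varrho^2$, while the left side has larger modulus. This is impossible. Hence $m=2$, so $X=\RH^3$, and the two small eigenvalues are nonreal conjugates $\alpha,\bar\alpha$.

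It remains to identify the action on $\R$. By the proof of Lemma \ref{lem:abelian}, some $a\in\Lambda_0$ has no fixed point. The translation number relative to $a$ is a nonzero homomorphism $\ell\colon\Lambda_0\to\R$. Up to a scalar, $\ell$ does not depend on the choice of $a$. So $\ell\circ Q$ is a positive multiple of $\ell$, and the multiplier must be $\omega$. By irreducibility, $\ell$ is injective.

Some element of $\Lambda_0$ therefore acts on the circle $\R/\langle a\rangle$ with irrational rotation number. Since $k\geq2$, Denjoy's theorem conjugates it to a rotation. In the resulting coordinate, $\Lambda_0$ acts on $\R$ by the dense group of translations $\ell(\Lambda_0)$. The element $\lambda_1$ normalizes this group, so it is affine with slope $\omega$. Placing the origin at its fixed point, we obtain the action of Example \ref{ex}(2). This is case (2), and Theorem \ref{thm:main} is proved.\qed

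\section{Applications and Related Results}\label{sec:appl}

In this section $\Lam$ is an $X$-foliation of class $C^2$ on $V$, with $\dim X\geq3$.

\subsection{The topology of the ambient manifold}

\begin{corollary}
The manifold $V$ is aspherical and $\pi_1(V)$ contains $\Z^2$. In particular $V$ carries no metric of negative sectional curvature.
\end{corollary}

\begin{proof}
The universal cover of $V$ is $X\times\R$. In case (1) of Theorem \ref{thm:main}, a finite index subgroup of $\pi_1(V)$ is a central extension of a cocompact lattice by $\Z$. In case (2), $\pi_1(V)$ contains $\Z^3$. The last assertion follows from Preissmann's theorem.
\end{proof}

Hyperbolic $3$-manifolds that fiber over the circle show that this fails for $X=\RH^2$.

\subsection{Leaves with property (T)}

Navas \cite{Na} proved that every action of a discrete Kazhdan group on the circle by $C^{1+\theta}$ diffeomorphisms, with $\theta>1/2$, has finite image. Theorem \ref{thm:main} allows us to apply this to foliations that are not assumed to have a compact leaf, or even an invariant measure.

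\begin{corollary}
Let $X$ be a quaternionic hyperbolic space of quaternionic dimension at least two, or the octonionic hyperbolic plane. Then a finite cover of $\Lam$ is isometric to a product $(\Gamma\bs X)\times S^1$. In particular all leaves are compact, and every harmonic measure is holonomy invariant.
\end{corollary}

\begin{proof}
A finite cover of $\Lam$ is the suspension of a $C^2$ action of a lattice $\Gamma<G$, and $\Gamma$ has property (T). By the theorem of Navas, a finite index subgroup acts trivially. The last assertion holds because harmonic functions on compact leaves are constant.
\end{proof}

\subsection{Unique ergodicity}

Deroin and Kleptsyn \cite[Theorem 1.1]{DK} proved that a transversely conformal foliation without transverse invariant measure has finitely many minimal sets. Each of them carries a unique harmonic probability measure, and every harmonic probability measure is a convex combination of these. From the uniqueness on a minimal set, Connell and Mart\'inez \cite{CM} deduce that $B$ acts uniquely ergodically over that set. In our setting the conclusion holds on all of $\hat V$.

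\begin{corollary}
If $\Lam$ has no transverse invariant measure, then it has exactly one minimal set and exactly one harmonic probability measure. When the $\zeta_t$ lie in $G$, the action of $B$ on $\hat V$ is uniquely ergodic.
\end{corollary}

\begin{proof}
The finite cover given by Theorem \ref{thm:main} has no transverse invariant measure either. So it is an Inoue foliation, which is minimal, or the suspension of a circle action with no finite orbit, which has a unique minimal set. Hence $\Lam$ has a unique minimal set, and by \cite{DK} it has a unique harmonic probability measure. The last assertion follows from the bijection in \cite[Theorem 1]{CM}.
\end{proof}

\begin{remark}
Transverse differentiability is needed even to define $\phi_t$, and we make no claim about foliations that are only transversely continuous. Also, the isometry in Theorem \ref{thm:main} is obtained as a homeomorphism. We do not assert that it is differentiable in the transverse direction.
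\end{remark}

\end{document}
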